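# The Bruen–Thas conjecture on maximal partial spreads holds for all large primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large prime $p$, every set of more than $p^2-p+2$ pairwise skew lines in $\mathrm{PG}(3,p)$ extends to a spread. This is best possible. We also determine the uncovered points in the extremal case, and prove an extension theorem for partial $t$-spreads in every dimension.

## 1. Introduction

A *partial spread* of $\mathrm{PG}(3,q)$ is a set of pairwise skew lines. If it has $q^2+1-\delta$ lines, then $\delta$ is its *deficiency*, and the $\delta(q+1)$ uncovered points are its *holes*. It is a *spread* if $\delta=0$. How large can a maximal partial spread be if it is not a spread?

**Previous results.** Bruen [Br] constructed maximal partial spreads with $q^2-q+2$ lines for odd $q>3$. Bruen and Thas [BT] conjectured in 1976 that this is the maximum, that is, $\delta\ge q-1$. Heden [He] found a counterexample with $q=7$ and $\delta=5$, so some small fields must be excluded.

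Mesner [Me] proved $\delta\ge\sqrt q+1$; improvements appear in [BM, MS]. For a prime $p$, the best bound I know of is
$$\delta\ge (p+3)/2,$$
which follows from Blokhuis's 1994 theorem on blocking sets [Bl].

**New results.** There is an absolute constant $p_0$ such that the following hold for every prime $p\ge p_0$.

**Theorem 1.** *A maximal partial spread of $\mathrm{PG}(3,p)$ that is not a spread has at most $p^2-p+2$ lines. If equality holds, its set of holes is a union of $p+1$ pairwise skew lines with two common transversals removed.*

Put $\theta_t=1+p+\dots+p^t$. A point set $S$ is *$p^t$-divisible* if $|S\cap H|\equiv|S|\pmod{p^t}$ for every hyperplane $H$.

**Theorem 2.** *Let $t\ge1$ and $\delta\le p-2$. Every $p^t$-divisible set of $\delta\theta_t$ points in $\mathrm{PG}(N,p)$ is a disjoint union of $\delta$ subspaces of dimension $t$. Consequently, if $t+1$ divides $N+1$, any $\theta_N/\theta_t-\delta$ pairwise disjoint $t$-spaces extend to a partition of $\mathrm{PG}(N,p)$ into $t$-spaces.*

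Govaerts and Storme [GS] proved this, also for multisets, when $\delta\le(p+1)/2$; see [Ku, Theorem 23]. For $t=1$ our range is optimal. I have not computed $p_0$, and I make no claim for small primes or proper prime powers.

**Method.** The key idea comes from the proof of the strong cylinder conjecture by Deng, Li and Zhang [DLZ]; see [Sz] for another proof of that conjecture. They weight planes by their excess of points and turn divisibility into a linear relation among values of polynomials. They then compare the many points that such a relation forces on a plane curve with upper bounds for rational points.

We make this comparison in space. Lemma 3 replaces the planar theory of Ellia and Peskine [EP] used in [DLZ]. Surfaces of low degree containing many points are treated separately, in the spirit of Guth and Katz [GK]. The outcome is that the set of holes is an integer combination of lines with few negative terms. An elementary argument then finishes the proof.

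## 2. Conventions and quoted results

Throughout, $p$ is a sufficiently large prime. Varieties and forms are over $K=\overline{\mathbb F}_p$, and *rational* means defined over $\mathbb F_p$. Curves are reduced but may be reducible. A curve of degree $d$ has $O(dp)$ rational points. In sums of functions, a rational line stands for the indicator function of its $p+1$ rational points. Write $\|f\|=\sum_x|f(x)|$.

We use three classical theorems.

**(LW)** [LW] An absolutely irreducible variety over $\mathbb F_p$ in $\mathbb P^3$, of bounded degree and dimension $j$, has $p^j+O(p^{j-1/2})$ rational points. The same holds for smooth projective curves of bounded genus.

**(SV)** [SV, Theorem 0.1] An irreducible plane curve of degree $d$, with $2\le d<p$, has at most $d(d+p-1)/2$ rational points. (If it is not defined over $\mathbb F_p$, Bézout's theorem gives the better bound $d^2$.)

**(KC)** (Kronecker–Castelnuovo; [Ca, MP].) In characteristic zero, an irreducible surface in $\mathbb P^3$ with a two-dimensional family of reducible plane sections is ruled by lines or is a Steiner surface, that is, a quartic projection of the Veronese surface.

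Suppose in (KC) that the surface $T$ has degree $\alpha\ge3$ and is not a cone. Let $\nu:\widetilde T\to T$ be its normalization. The conclusion then says that $(\widetilde T,\nu^*\mathcal O(1))$ is either $(\mathbb P^2,\mathcal O(2))$ or a scroll $(\mathbb P(\mathcal E),\mathcal O(1))$. Here $\mathcal E$ has rank 2 and degree $\alpha$ on a smooth curve $B$.

For bounded $\alpha$ this also holds in all large characteristics. Indeed, the hypotheses are constructible conditions on the coefficients of $T$ over $\mathbb Z$, and the conclusion spreads out from each point of characteristic zero. Noetherian induction leaves only finitely many characteristics.

Fix a vector representing each point. A *relation of degree $D$* is a finitely supported $K$-valued function $c$ on projective space such that $\sum_xc(x)F(x)=0$ for every form $F$ of degree $D$. Changing representatives only rescales the values of $c$. We use the following standard facts.

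* If $G$ is a form, then $Gc$ is a relation of degree $D-\deg G$.
* A nonzero relation of degree $D$ has at least $D+2$ points in its support.
* **(RM)** If $f:\mathbb F_p^j\to K$ is orthogonal to all polynomials of degree at most $D$, then $f$ is a polynomial of degree less than $j(p-1)-D$. This is Reed–Muller duality.

## 3. Relations and curves

**Lemma 3.** *Let $F,G$ be coprime forms on $\mathbb P^3$ of positive degrees $a,b$, and put $\sigma=a+b-2$. Let $X\subseteq V(F,G)$ be the support of a relation $c$ of degree $D\ge2\sigma$. Then $X$ lies on a curve $C$ with*
$$(D+2-2\sigma)\deg C\le|X|.$$

*Proof.* Choose coordinates so that the line $x_0=x_1=0$ misses $V(F,G)$ and $x_0$ has no zero on $X$. Normalize $x_0=1$, write $z=x_1$, and put $A=K[z,x_2,x_3]/(F,G)$. Let $A_{\le m}$ be the image of the polynomials of degree at most $m$, and let $I\subseteq A$ be the ideal of $X$.

The complete intersection $K[x_0,\dots,x_3]/(F,G)$ is a free graded $K[x_0,x_1]$-module with generators of degree at most $\sigma$. Hence $A$ has a $K[z]$-basis $e_i\in A_{\le d_i}$, with $d_i\le\sigma$, such that $A_{\le m}$ is spanned by the $z^je_i$ with $j+d_i\le m$.

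Define a $K[z]$-linear map $\lambda:A\to K(z)$ on this basis by
$$\lambda(e_i)=\sum_{x\in X}\frac{c(x)e_i(x)}{z-z(x)}.$$
Expand at infinity. Since $c$ is a relation, $\deg\lambda(e_i)\le d_i-D-2$. Therefore
$$\deg\lambda(h)<0\qquad(h\in A_{\le D+1}).\tag{1}$$
Also, for every $h\in A$,
$$\lambda(h)\equiv\sum_{x\in X}\frac{c(x)h(x)}{z-z(x)}\pmod{K[z]}.\tag{2}$$

Let $J=\{h:\lambda(hA)=0\}$. This is an ideal, and $A/J$ is torsion-free over $K[z]$, say of rank $d$. So $V(J)$ has no isolated points. Its closure $C$ misses the line $x_0=x_1=0$, so intersecting with a general plane $z=\text{const}$ gives $\deg C\le d$.

If $h\in J$, apply (2) to $hh'$, where $h'$ is nonzero at exactly one point of $X$. This shows that $h$ vanishes at that point. Hence $X\subseteq C$.

Put $m=D+1-\sigma$. If $h\in I\cap A_{\le m}$, then $\lambda(he_i)$ is a polynomial by (2), and so is zero by (1). Thus $I\cap A_{\le m}\subseteq J$.

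Choose $d$ of the $e_i$ that are $K[z]$-independent modulo $J$. Their multiples $z^je_i$, for $0\le j\le m-\sigma$, are then linearly independent as functions on $X$. This gives $d(m-\sigma+1)\le|X|$. ∎

**Lemma 4.** *Fix $0<\varepsilon\le1/40$. Let $X\subset\mathbb P^3$ be the support of a relation of degree at least $(1-\varepsilon)p$. Suppose that $|X|\le p^2$ and that $|X\cap T|\le\frac13\varepsilon^2p^2\deg T$ for every irreducible surface $T$. Then $X$ lies on a curve $C$ with $(1-4\varepsilon)p\deg C\le|X|$.*

*Proof.* By counting coefficients, $X$ lies on a squarefree form $F=F_1\cdots F_k$ of degree $a=O(p^{2/3})$. Let the $F_i$ be irreducible of degrees $\alpha_i$, and put $b=\lfloor\varepsilon p\rfloor$.

The forms of degree $b-a+\alpha_i$, taken modulo $F_i$, form a space of dimension at least
$$\alpha_i(b-a)^2/2>|X\cap V(F_i)|.$$
So some such form $G_i$ vanishes on $X\cap V(F_i)$ and is not divisible by $F_i$. Then $G=\sum_iG_iF/F_i$ has degree $b$, vanishes on $X$, and is coprime to $F$. Apply Lemma 3. ∎

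From now on, $\tau=10^{-4}$.

**Lemma 5.** *Let $X\subseteq\mathrm{PG}(3,p)$ be the support of a relation of degree at least $0.99p$, with $|X|\le\tau p^2$. Then $X$ lies on a curve of degree at most $2\tau p$. If $X\ne\varnothing$, some rational line contains at least $0.9p$ points of $X$.*

*Proof.* Lemma 4 with $\varepsilon=1/40$ gives a curve of degree at most $|X|/(0.9p)\le2\tau p$. If $X\neq\varnothing$, some irreducible component $\Gamma$, of degree $d$, contains $M=\lceil0.9pd\rceil$ points of $X$. If $d=1$, we are done.

Suppose $d\ge2$. There are at least $p^3/2$ rational points off $\Gamma$. One of them is therefore collinear with at most $M^2/p^2\le M/100$ pairs of the $M$ points. Projecting from it gives an irreducible plane curve of degree at most $d$ with at least $0.89pd$ rational points. This is too many for a line, and otherwise contradicts (SV). ∎

## 4. The main proposition and first counts

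We allow a few multiple points, as Theorem 2 requires this. Write $w(Y)$ for the sum of $w$ over the rational points of $Y$.

**Proposition 6.** *Let $1\le\delta\le p-1$. Let $w:\mathrm{PG}(3,p)\to\mathbb Z_{\ge0}$ have total weight $n=\delta(p+1)$ and support $S$. Suppose that*

* *$w(\pi)\equiv\delta\pmod p$ for every rational plane $\pi$;*
* *$\sum_xw(x)(w(x)-1)\le p$;*
* *$S$ contains no line of $\mathrm{PG}(3,p)$.*

*Then $\delta=p-1$ and $w=\ell_0+\dots+\ell_p-m_1-m_2$, where the $\ell_i$ are pairwise skew lines and $m_1,m_2$ are distinct common transversals.*

The proof occupies Sections 4–7. All implied constants are absolute.

Define $w^*(\pi)=(w(\pi)-\delta)/p\in\mathbb Z_{\ge0}$. Double counting gives, for rational points $x$ and rational lines $\ell$,
$$\sum_\pi w^*(\pi)=n,\qquad\sum_{\pi\ni x}w^*(\pi)=\delta+pw(x),\qquad\sum_{\pi\supset\ell}w^*(\pi)=w(\ell).\tag{3}$$
Evaluating $\sum_{x\in\pi}w(x)w^*(\pi)$ over all incident pairs in two ways gives $\sum w^2=\sum (w^*)^2$. Hence $\sum w^*(w^*-1)\le p$. It follows that
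$$w,\,w^*\le2\sqrt p,\qquad w(\pi)\le3p^{3/2},\qquad\sum_{\pi\ni x}w^*(\pi)\le3p^{3/2},\qquad\|w-1_S\|\le p.\tag{4}$$
Every rational line contains a point of weight zero. Applying (3) at that point gives
$$w(\ell)\le\delta\le p-1.\tag{5}$$

For a nonzero rational linear form $L$ with zero plane $\pi$, we have $\sum_xw(x)L(x)^{p-1}=n-w(\pi)=0$ in $\mathbb F_p$. The left side has degree less than $p$ in the coefficients of $L$, so it vanishes identically. The multinomial coefficients involved are nonzero. Hence **$w$ is a relation of degree $p-1$**. For the same reason, so is every rational line.

**Lemma 7.** *An irreducible curve $\Gamma$ of degree $d$, other than a rational line, contains at most $0.6pd$ points of $S$.*

*Proof.* A nonrational line has at most one rational point. If $d\ge2$, at most one plane contains $\Gamma$, and every other plane meets it in at most $d$ points. With $X=S\cap\Gamma$, equations (3) and (4) give
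$$(p+\delta)|X|\le\sum_\pi w^*(\pi)|X\cap\pi|\le\delta(p+1)d+2\sqrt p\,|X|.$$
The claim follows because $\delta<p$. ∎

Call a rational line $\ell$ *long* if $w(\ell)\ge p/2$.

**Lemma 8.** *Only $O(\sqrt p)$ long lines pass through any rational point or lie in any rational plane.*

*Proof.* Take $k$ long lines through $x$, and let $k_\pi$ of them lie in $\pi$. Then $\sum_\pi k_\pi(k_\pi-1)\le k^2$. By (3), (4) and Cauchy–Schwarz,
$$\frac{kp}2\le\sum_{\pi\ni x}w^*(\pi)k_\pi\le\sum_{\pi\ni x}w^*(\pi)+k\Big(\sum_{\pi\ni x}w^*(\pi)^2\Big)^{1/2}=O(p^{3/2}+kp^{3/4}).$$
Thus $k=O(\sqrt p)$. The argument for planes is dual, with $w$ in place of $w^*$. ∎

## 5. Surfaces containing many points

Fix $\varepsilon=10^{-6}$. Call an irreducible surface $T$ *heavy* if $|S\cap T|>\frac13\varepsilon^2p^2\deg T$.

Heavy surfaces have bounded degree, since $|S|\le p^2$. Two distinct irreducible surfaces of bounded degree share $O(p)$ rational points. So there are only $O(1)$ heavy surfaces. For the same reason, each equals its Frobenius conjugate and is defined over $\mathbb F_p$.

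**Lemma 9.** *If a heavy surface $T$ is not a hyperbolic quadric, there is a set $\mathcal L_T$ of rational lines on $T$ with*
$$\Big\|1_{S\cap T}-\sum_{\ell\in\mathcal L_T}\ell\Big\|=O(p^{5/3}).$$

*Proof.* **Step 1: many plane sections are reducible.** By (4), $T$ is not a plane. Call a plane *exceptional* if the equation of $T$ restricts to a reducible form on it. Put $N_\pi=|T(\mathbb F_p)\cap\pi|$. Always $N_\pi=O(p)$, and $N_\pi=p+O(\sqrt p)$ for nonexceptional rational $\pi$. By (3) and (LW),
$$\sum_\pi w^*(\pi)(N_\pi-p)=\delta|T(\mathbb F_p)|+p\,w(T)-pn=p\,w(T)+O(p^{5/2}).$$
Since $\sum w^*(w^*-1)\le p$, we obtain
$$p\,w(T)\le\sum_{\substack{\pi\text{ exceptional}\\ w^*(\pi)>0}}\max(N_\pi-p,0)+O(p^{5/2}).\tag{6}$$

So there are $\gg p^2$ exceptional planes with $w^*(\pi)>0$ and $N_\pi>p$. This excludes elliptic quadrics, whose exceptional rational planes have $N_\pi=1$. It also excludes cones by (4), since their exceptional planes all contain the vertex, which is rational.

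Hence $\alpha=\deg T\ge3$, and the exceptional planes form a family of dimension at least two. By (KC), $\widetilde T$ is $\mathbb P^2$ or a scroll. These structures are defined over $\mathbb F_p$. Indeed, every form of $\mathbb P^2$ over a finite field is trivial, and a scroll of degree at least 3 has only one ruling by lines.

**Step 2: a relation on $\widetilde T$.** Let $F$ be the equation of $T$. Choose a nonzero form $G$ of degree $O(p^{2/3})$ vanishing on $S\setminus T$. After removing factors $F$, we may assume $F\nmid G$.

In coordinates where $F$ is monic in $x_3$, put $F'=\partial F/\partial x_3\ne0$. By the classical theorem on the different, $F'$ multiplies the integral closure of $K[x_0,\dots,x_3]/(F)$ into that ring. Put
$$c=GF'w,\qquad D=p-1-\deg(GF')=p-O(p^{2/3}).$$

The support of $c$ consists of all but $O(p^{5/3})$ points of $S\cap T$. These points are smooth, so we regard them as rational points of $\widetilde T$. For $\phi\in H^0(\widetilde T,\nu^*\mathcal O(D))$, the product $F'\phi$ is the restriction of a form. Therefore
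$$\sum_xc(x)\phi(x)=0.\tag{7}$$

**Step 3: $T$ is not a Steiner surface.** Suppose it is. Then (7) is a nonzero relation of degree $2D$ on $\mathrm{PG}(2,p)$. Choose a rational affine chart meeting its support, and multiply by the equation of the line at infinity. By (RM), the result is a nonzero polynomial of degree $O(p^{2/3})$ on $\mathbb F_p^2$. Thus
$$w(T)\ge p^2-O(p^{5/3}).$$

On the other hand, planes pull back to conics. The $O(p)$ rational singular points of $T$ contribute $O(p^{5/2})$ to the sum in (6), by (4). So in (6) we may replace $N_\pi$ by the number of rational points on the corresponding conic. This number is at most $p+1$ unless the conic is a pair of rational lines, in which case it is $2p+1$.

A line of $\mathbb P^2$ that maps to a line does so two-to-one, so it lies over the singular locus. There are $O(1)$ such lines. Every other line lies in the pullback of exactly one plane. Hence at most $p^2/2+O(p)$ rational planes give pairs of rational lines. Now (6) gives $w(T)\le p^2/2+O(p^{3/2})$, a contradiction.

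**Step 4: scrolls.** We have $\widetilde T=\mathbb P(\mathcal E)$ over $B$, and $H^0(\widetilde T,\nu^*\mathcal O(D))=H^0(B,\mathrm{Sym}^D\mathcal E)$. The genus $\gamma$ of $B$ is bounded, because $B$ is birational to a general plane section of $T$.

Fix $s_0\in B(K)$. The linear forms vanishing on the line over $s_0$ give two independent sections of $\mathcal E(-s_0)$. Their determinant is a section of a line bundle of degree $\alpha-2>0$, so it vanishes at some point $s_1$. Hence $\mathcal E(-s_0-s_1)$ has a nonzero section, and $\mathcal E$ has a line subbundle $L$ of degree at least 2. The quotient $L'=\mathcal E/L$ has degree at least 1, because $\nu^*\mathcal O(1)$ is ample.

Let $Z$ be the sum of the rational points of $B$, so that $\deg Z=p+O(\sqrt p)$. Choose an integer $0\le u=O(p^{2/3})$ with $D+u\ge\deg Z+2\gamma$. The subbundle
$$\mathcal F=L^{u}\otimes\mathrm{Sym}^{D-u}\mathcal E\subseteq\mathrm{Sym}^D\mathcal E$$
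has a filtration with quotients $L^i\otimes (L')^{D-i}$ for $u\le i\le D$. Each has degree at least $D+u$. Thus $H^1(\mathcal F(-Z))=0$, and a section of $\mathcal F$ can be prescribed arbitrarily at the points of $Z$.

Apply (7) to sections that vanish at all points of $Z$ except one point $s$. Let $\lambda_s$ be the linear form on the fibre over $s$ that spans $L_s$. We find that $\lambda_s^uc$ is a relation of degree $D-u$ on this fibre. So each rational fibre contains either at most one point of $\operatorname{supp}c$, or at least $D-u+2=p-O(p^{2/3})$ such points. Take $\mathcal L_T$ to be the images of the fibres of the second kind. ∎

## 6. Writing $w$ as a combination of lines

The next lemma turns an approximate representation into an exact one.

**Lemma 10.** *Let $Q$ be a nonzero form of bounded degree, possibly constant. Let $\mathcal L$ be a set of at most $2p$ rational lines. Suppose that $e=w-\sum_{\ell\in\mathcal L}\ell$ is nonzero at no more than $\tau p^2$ points outside $V(Q)$. Then there are a set $\mathcal M$ of at most $2\tau p$ rational lines, none contained in $V(Q)$, and integers $c_m$ with $|c_m|\le7$, such that*
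$$e\equiv\sum_{m\in\mathcal M}c_m\,m\pmod p\quad\text{outside }V(Q).$$

*Proof.* By Lemma 5, the support $X$ of the relation $Qe$ lies on a curve $C$ of degree at most $2\tau p$. Discard the components that miss $X$. Let $\mathcal M$ be the set of rational lines in $C$.

Suppose some $x\in X$ lies on no line of $\mathcal M$. For each $m\in\mathcal M$, multiply $Qe$ by a linear form vanishing on $m$ but not at $x$. This gives a nonzero relation supported on the other components of $C$. A rational line meets those components in at most $2\tau p$ points, contradicting Lemma 5. So $\mathcal M$ covers $X$.

Fix $m\in\mathcal M$. For each other line of $\mathcal M$, choose a linear form vanishing on it but not identically on $m$. Let $h$ be the product of these forms with $Q$, and put $u=\deg h\le3\tau p$. Then $he$ is a relation of degree $p-1-u$ supported on $m$. Multiplying by one more linear form removes one point of $m$. By (RM), $he$ agrees with a polynomial $P$ of degree at most $u$ on the remaining affine line.

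By (5),
$$\sum_{x\in m}|e(x)|\le(p-1)+(p+1)+2p=4p.$$
So some integer $c_m$ with $|c_m|\le7$ is the value of $e$ at no fewer than $p/30>u$ points of the affine line. Hence $P=c_mh$ on that line. It follows that $e\equiv c_m$ at all but $u+1$ points of $m$.

The relation $Q\,(e-\sum c_mm)$ is supported on the lines of $\mathcal M$, with at most $6\tau p$ points on each. Any other line contains at most $|\mathcal M|$ points of its support. By Lemma 5, this relation is zero. ∎

**Lemma 11.** *There is a set $\mathcal L$ of at most $2p$ rational lines with $\|w-\sum_{\ell\in\mathcal L}\ell\|\le\tau p^2$.*

*Proof.* The bound on $|\mathcal L|$ follows from the norm bound by comparing total weights, both here and in (8) below.

**Points on no heavy surface.** Let $S_0$ be the set of these points of $S$. Multiplying $w$ by the equations of all heavy surfaces gives a relation of degree $p-O(1)$ with support $S_0$. By Lemma 4, $S_0$ lies on a curve of degree $d\le2p$ with $(1-4\varepsilon)pd\le|S_0|$. We may assume that every component meets $S_0$.

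Let $\mathcal L_0$ be the set of rational lines in this curve, and let $d'$ be the total degree of the other components. By (5) and Lemma 7, $|S_0|\le pd-0.4pd'$. Hence $d'\le20\varepsilon p$, and at most $12\varepsilon p^2$ points of $S_0$ lie on no line of $\mathcal L_0$. Therefore
$$\Big\|1_{S_0}-\sum_{\mathcal L_0}\ell\Big\|\le(p+1)d-|S_0|+24\varepsilon p^2\le33\varepsilon p^2.$$

Let $Q$ be the product of the equations of the heavy hyperbolic quadrics. Let $\mathcal L_1$ be the union of $\mathcal L_0$ and the sets from Lemma 9, omitting the $O(1)$ lines that lie on two heavy surfaces. No line of $\mathcal L_1$ lies in $V(Q)$, and
$$\Big\|w\,1_{\{Q\ne0\}}-\sum_{\mathcal L_1}\ell\Big\|\le34\varepsilon p^2.\tag{8}$$

**Hyperbolic quadrics.** By Lemma 10, there is a relation
$$e'=w-\sum_{\mathcal L_1}\ell-\sum_{\mathcal M}c_mm$$
of degree $p-1$ that is supported, modulo $p$, on $V(Q)$. Each of the $O(p)$ subtracted lines meets $V(Q)$ in $O(1)$ points. So $e'=1_S$ at all but $O(p)$ rational points of $V(Q)$.

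Fix a heavy hyperbolic quadric $T$. Choose rational coordinates in which its affine part is $\{(1:y:z:yz)\}$. Let $g$ be the product of the other factors of $Q$, and put $k=\deg g+2=O(1)$. Since $x_0ge'$ is a relation of degree $p-k$,
$$\sum_{y,z\in\mathbb F_p}g(y,z)e'(y,z)\phi(y)\psi(z)=0\qquad(\deg\phi,\deg\psi\le p-k).$$

Take distinct $y_1,\dots,y_k$ and distinct $z_1,\dots,z_k$ in $\mathbb F_p$. Let $\phi$ and $\psi$ vanish at the respective remaining elements of $\mathbb F_p$. We obtain
$$R_\omega:=\sum_{i,j}\frac{\omega_{ij}\,g(y_i,z_j)}{\prod_{i'\ne i}(y_i-y_{i'})\prod_{j'\ne j}(z_j-z_{j'})}=0,\qquad\text{where }\omega_{ij}=e'(y_i,z_j).\tag{9}$$

Now fix a $0/1$ matrix $\omega$, and regard $R_\omega$ as a rational function of $2k$ variables. Multiply it by $(y_1-y_2)(z_1-z_2)$ and set $y_2=y_1$, $z_2=z_1$. The result is $\omega_{11}-\omega_{12}-\omega_{21}+\omega_{22}$ times a nonzero rational function. So if this alternating sum is nonzero, the numerator of $R_\omega$ is a nonzero polynomial of bounded degree.

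Choose the $y_i,z_j$ uniformly at random. With probability $1-O(1/p)$, equation (9) holds with $\omega_{ij}=1_S(y_i,z_j)$. There are only $O(1)$ such matrices. The Schwartz–Zippel lemma therefore shows that the alternating sum vanishes with probability $1-O(1/p)$.

Fixing suitable $y_2,z_2$, we get
$$1_S(y,z)=a(y)+b(z)-c_0$$
for all but $O(p)$ pairs $(y,z)$, where $a$, $b$ and $c_0$ take values in $\{0,1\}$. If $a(y)\ne c_0$ and $b(z)\ne c_0$, the right side is $2$ or $-1$. So one of $a,b$ equals $c_0$ with only $O(\sqrt p)$ exceptions.

Thus $S\cap T$ differs in $O(p^{3/2})$ points from a union of lines of one regulus. Add these lines to $\mathcal L_1$ for every such $T$, again omitting lines on two heavy surfaces. By (8), the total error is at most $35\varepsilon p^2<\tau p^2$. ∎

## 7. Proof of Proposition 6

Lemmas 11 and 10, with $Q=1$, give
$$w\equiv\sum_{\mathcal L}\ell+\sum_{\mathcal M}c_mm\pmod p.$$
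A line that is not long has more than $p/2$ points outside $S$. So by Lemma 11, at most $2\tau p$ lines of $\mathcal L$ are not long. Also $\sum|c_m|\le14\tau p$.

By Lemma 8, the right side has absolute value at most $16\tau p+O(\sqrt p)$ everywhere. By (4), the congruence is therefore an equality of integers. After cancelling, write it as
$$w=\sum_{\ell\in\mathcal P}\ell-\sum_{m\in\mathcal N}m,\tag{10}$$
where $\mathcal P$ and $\mathcal N$ are multisets with no common line. We have $r:=|\mathcal N|\le p/500$ and $|\mathcal P|=\delta+r$. At most $p/100$ members of $\mathcal P$ pass through any point or lie in any plane.

Two observations hold for *any* representation (10) with no common line.

* **(a)** Every point of a negative line lies on a positive line, since $w\ge0$.
* **(b)** Every positive line meets negative lines in at least two points, since by (5) it has at least two points of weight zero.

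A repeated negative line would meet at least $2(p+1)>|\mathcal P|$ members of $\mathcal P$. So the negative lines are distinct.

By (a), each negative line misses at most $\delta+r-(p+1)\le r$ members of $\mathcal P$. Hence any set of at most four negative lines, if nonempty, has more than $p/2$ common transversals in $\mathcal P$, counted with multiplicity. At least three of these are distinct.

A common transversal of two intersecting lines passes through their common point or lies in their plane. At most $p/50$ members of $\mathcal P$ do so. Thus the negative lines are pairwise skew.

Suppose $r\ge3$. Three negative lines determine a regulus $\mathcal R$ on a quadric $T$, with opposite regulus $\mathcal R'$. Any further negative line meets three lines of $\mathcal R'$, so it belongs to $\mathcal R$. No line of $\mathcal R'$ is repeated in $\mathcal P$, since it would then have no point of weight zero.

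Let $r'$ be the number of lines of $\mathcal R'$ absent from $\mathcal P$. Let $s$ be the number of members of $\mathcal P$ outside $\mathcal R'$. By (b), these $s$ lines are not in $\mathcal R$, so each meets $T$ in at most two points. By (a), they cover the $rr'$ points where a negative line meets an absent line of $\mathcal R'$. Hence $s\ge rr'/2$, and
$$p-1\ge\delta=(p+1-r')+s-r\ge p-1+\tfrac12(r-2)(r'-2).$$

So $r'\le2$. Since $\sum_{\mathcal R}\ell=\sum_{\mathcal R'}\ell$, we can rewrite (10) so that its only negative lines are the $r'$ absent lines of $\mathcal R'$.

In all cases, then, $w$ has a representation (10) with at most two negative lines, which are skew if there are two. By (b) there are exactly two, say $m_1,m_2$, and every positive line meets both. By (a), $\delta+2=|\mathcal P|\ge p+1$.

Therefore $\delta=p-1$, and the positive lines match the points of $m_1$ bijectively with those of $m_2$. Since $m_1$ and $m_2$ are skew, these lines are pairwise skew. ∎

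## 8. Proofs of the theorems

**Proof of Theorem 1.** Let $S$ be the set of holes of a maximal partial spread of deficiency $1\le\delta\le p-1$. Then $|S|=\delta(p+1)$, and $S$ contains no line. Every line meets every plane in $1$ point modulo $p$. So the number of holes in a plane is congruent to $1-(p^2+1-\delta)\equiv\delta$. Apply Proposition 6 to $w=1_S$. ∎

**Proof of Theorem 2 for $t=1$.** Let $|S|=n=\delta(p+1)$ with $1\le\delta\le p-2$. Removing a line preserves divisibility, so it suffices to find one line in $S$. Enlarge the ambient space so that $N\ge4$.

The secants of a set of $n$ points cover fewer than $p^5$ points. So we can project $S$ injectively, one dimension at a time, into $\mathrm{PG}(4,p)$. There, some point outside the image is collinear with at most $n(n-1)(p-1)/p^4<\delta$ ordered pairs of its points. Projecting from it gives a multiset $w$ in $\mathrm{PG}(3,p)$ with $\sum w(w-1)<\delta$. All its plane weights are congruent to $\delta$.

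Subtract lines contained in the support for as long as possible. The first two hypotheses of Proposition 6 persist, with $\delta$ decreasing by one each time. Since $\delta\le p-2$, the process can stop only at zero. Thus $w=\ell_1+\dots+\ell_\delta$.

Now $\sum_iw(\ell_i)=\sum w^2<\delta(p+2)$, so $w(\ell_i)=p+1$ for some $i$. The preimage of this line is a subspace $U$ of codimension 2 with $|S\cap U|=p+1$.

Suppose a hyperplane of $U$ misses $S$. Project from it onto a plane. The image of $S$ has a point of weight $p+1$. Since $n<p^2$, it also has a point of weight zero. The $p+1$ lines through the latter point each have weight at least $\delta$, and their total weight is $\delta(p+1)$. So each has weight exactly $\delta<p+1$, a contradiction.

Hence $S\cap U$ is a set of $p+1$ points meeting every hyperplane of $U$. By the Bose–Burton theorem [BB], such a set is a line. ∎

**Proof of Theorem 2 for $t\ge2$.** We use induction on $t$. Assume $\delta\ge1$, and enlarge the space so that $N\ge3$ and $S$ is a proper subset. Since $\delta\theta_{t-1}<p^t$, every hyperplane satisfies
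$$|S\cap H|=\delta\theta_{t-1}+p^tj(H),\qquad j(H)\in\mathbb Z_{\ge0}.$$
Call $H$ *good* if $j(H)=0$.

For $W$ of codimension 2, we have $\sum_{H\supset W}|S\cap H|=|S|+p|S\cap W|$. So hyperplane sections of $S$ are $p^{t-1}$-divisible. By induction, a good section is a disjoint union of $\delta$ subspaces of dimension $t-1$, which we call its *pieces*. Since $\delta<p+1$, every line contained in a good section lies in one piece.

Let $v\notin S$. The mean of $|S\cap H|$ over hyperplanes through $v$ is less than $|S|/p$. So the proportion of these that are not good is less than $\delta/p^{t+1}<1/\theta_2$. The proportion containing a given plane through $v$ is $\theta_{N-3}/\theta_{N-1}\ge1/\theta_2$. Therefore every plane not contained in $S$ lies in a good hyperplane. In particular, every point lies in a good hyperplane.

If two intersecting lines lie in $S$, then so does their plane. Otherwise that plane would lie in a good hyperplane, and both lines would lie in the same piece, a contradiction.

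Thus "$x=y$, or the line $xy$ lies in $S$" is an equivalence relation on $S$. Its classes are subspaces, and their nonempty intersections with a good hyperplane are exactly the pieces of that hyperplane.

Every class has dimension at least $t-1\ge1$, so it meets every good hyperplane. Hence there are exactly $\delta$ classes, each of dimension at most $t$. Since $|S|=\delta\theta_t$, each has dimension $t$.

Finally, the whole space and every $t$-space are $p^t$-divisible. So the points left uncovered by pairwise disjoint $t$-spaces form a $p^t$-divisible set. This gives the last assertion. ∎
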